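\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\ext}{\mathcal E}
\newcommand{\BR}{\mathcal B}
\newcommand{\Ca}{\mathcal C}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Flat perturbations of the hyperbolic paraboloid]
{On the failure of restriction and Bochner--Riesz estimates for flat perturbations of the hyperbolic paraboloid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification.} 42B10, 42B15, 43A70}
\thanks{{\em Key words and phrases.} hyperbolic hypersurface, Fourier restriction, Bochner--Riesz multiplier, local field}

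\begin{abstract}
We study the surfaces $z=xy+h(y)$, and their higher-dimensional analogues, when $h$ is not of finite type.
Over every local field of positive characteristic we construct a smooth hypersurface of this kind, with non-vanishing curvature and optimal Fourier decay, for which Stein's restriction conjecture fails on the critical line. In characteristic two, no estimate on that line beyond Stein--Tomas need hold. For each finite order of smoothness the conjecture fails even for bounded data.
Over the reals, we determine which critical-line estimates for Bochner--Riesz operators of order in $(-1/2,0)$ hold for all smooth hypersurfaces of a given indefinite signature. We also show that the Bochner--Riesz conjecture does not extend to hyperbolic hypersurfaces of class $C^k$, for any finite $k$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The purpose of this article is to test whether the sharp estimates expected for elliptic hypersurfaces can hold for all smooth hypersurfaces of non-vanishing curvature, whatever the signs of their principal curvatures. We shall see that several of them cannot.

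Let $\ext_\phi$ be the Fourier extension operator for a compact piece of the graph of a function $\phi$ of $n$ variables with non-degenerate Hessian. Stein's conjecture predicts that
\begin{equation}\label{stein}
\|\ext_\phi f\|_{L^r}\le C\|f\|_{L^q}\qquad\text{if}\quad r>2+\frac2n\quad\text{and}\quad \frac1{q'}\ge\frac{n+2}{nr}.
\end{equation}
The exponents with equality in the last condition form the {\it critical line}. The Stein--Tomas theorem \cite{St} gives \eqref{stein} for $r\ge 2+4/n$.

For the saddle $z=xy$ in $\R^3$, Lee \cite{Le} and Vargas \cite{Va} proved \eqref{stein} off the critical line for $r>10/3$, and Stovall \cite{Sto} reached the line. Buschenhenke, M\"uller and Vargas \cite{BMV1}, \cite{BMV2} obtained the range $r>10/3$, off the line, for $z=xy+h(y)$ with $h$ of finite type. General smooth hyperbolic surfaces were treated, again off the line, in \cite{BMV3}, \cite{GO} and, for $r>22/7$, by Guo, Liu and Xi \cite{GLX}, following Demeter and Wu \cite{DW}. The range $r>3$ has recently been obtained for positively curved surfaces \cite{OA1}, and Temur \cite{Te} has used those methods to obtain it for the saddle. Craig and Stovall \cite{CS} have reached the critical line for $r>22/7$ under a finite type hypothesis. So far, then, finite type has been removable only at the price of giving up the critical line.

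\medskip

We consider the phases
\begin{equation}\label{phase}
\phi(u,v,w)=B(u,v,w)+h(v),\qquad B(u,v,w):=u\cdot v+Q(w),
\end{equation}
where $u$ and $v$ have the same dimension and $Q$ is a non-degenerate quadratic form in the remaining variables. If $n=2$ these are the phases of \cite{BMV2}. The Hessian determinant of $\phi$ does not depend on $h$.

Our first result concerns \eqref{stein} itself, over a local field $K=\F((\varpi))$, where $\F$ is a finite field of characteristic $\ell$ (see \cite{HW}, \cite{MT} for restriction theory over local and finite fields). Let $\cO=\F[[\varpi]]$, normalize $|\varpi|=1/\#\F$, and give $\cO$ Haar measure $1$. Put
$$
\psi\Big(\sum_i c_i\varpi^i\Big):=e^{2\pi i\Tr_{\F/\F_\ell}(c_{-1})/\ell},\qquad
\ext_\phi f(x,t):=\int_{\cO^n}f(\xi)\,\psi\big(x\cdot\xi+t\phi(\xi)\big)\,d\xi .
$$
The classes $C^k$ over $K$ are defined as usual by divided differences; see Section \ref{glue}. If $\ell=2$ we assume that $n$ is even, since otherwise no Hessian is invertible. Set
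$$
\kappa:=\lfloor n/\ell\rfloor\quad\text{if $\ell$ is odd},\qquad \kappa:=2\lfloor n/4\rfloor\quad\text{if }\ell=2 .
$$

\begin{thm}\label{thmK}
Assume that $\kappa\ge1$. There is a non-degenerate quadratic form $Q$ on $K^{n-2\kappa}$ such that the following hold for the phase \eqref{phase}, with $u,v\in\cO^\kappa$.
\begin{itemize}
\item[(a)] There is a function $h\in C^\infty$ such that $\ext_\phi$ is unbounded from $L^q(\cO^n)$ to $L^r(K^{n+1})$ at every point of the critical line with
$$2\le r<2+\frac{2}{n-\kappa}.$$
\item[(b)] For every integer $k\ge2$ there is a function $h\in C^k$ such that $\ext_\phi$ is unbounded from $L^\infty(\cO^n)$ to $L^r(K^{n+1})$ whenever
$$2\le r<2+\frac{2}{n-\kappa/(k+1)}.$$
\end{itemize}
In both cases $\phi$ has the same constant Hessian as $B$, satisfies $|\ext_\phi1(x,t)|\le|t|^{-n/2}$, and obeys the Stein--Tomas estimate.
\end{thm}

Both upper limits exceed $2+2/n$, so Stein's conjecture for smooth hypersurfaces is false in every positive characteristic. In characteristic $3$ it fails in $K^4$. If $\ell=2$ and $4$ divides $n$, then the limit in (a) equals $2+4/n$, and the Stein--Tomas range is the whole truth on the critical line.

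\medskip

We turn to Euclidean space. Fix $\chi\in C_0^\infty(\R^{n+1})$ equal to $1$ near the origin, and let $\Omega\subset\R^n$ be an open ball containing the projection of $\supp\chi$. For a real function $\phi$ on $\overline\Omega$ with $\phi(0)=0$, and $\delta>-1$, the Bochner--Riesz operator $\BR^\delta_\phi$ is the Fourier multiplier operator with symbol
$$
M^\delta_\phi(\xi,\tau):=\chi(\xi,\tau)\,\big(\tau-\phi(\xi)\big)_+^\delta .
$$
We fix $1\le m\le n/2$ and take $u,v\in\R^m$ and $Q(w)=|w|^2$ in \eqref{phase}. Up to a reflection, this covers every indefinite signature.

For negative order $\delta=-\alpha$, the critical line is
\begin{equation}\label{line}
\frac1p-\frac1q=\frac{2\alpha}{n+2}.
\end{equation}
For elliptic $\phi$, the operator is conjectured to map $L^p$ to $L^q$ at all points of \eqref{line} at which both $1/p$ and $1/q'$ exceed $(n+2\alpha)/(2n+2)$. Bak \cite{Ba} proved this in the plane. In higher dimensions it is known for all $\alpha$ above a threshold smaller than $1/2$; see \cite{CKLS}, \cite{KL}. Mandel and Schippa \cite{MS} proved the same range for every signature when $\alpha\ge1/2$, and obtained non-sharp bounds for $\alpha<1/2$. It is exactly for $\alpha<1/2$ that the conjectured segment contains points with $p>2$. Our second result settles this remaining case on the critical line.

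\begin{thm}\label{thmneg}
Let $0<\alpha<1/2$, and let $1\le p,q\le\infty$ satisfy \eqref{line}.
\begin{itemize}
\item[(a)] If $p\le2\le q$, then $\BR^{-\alpha}_\phi:L^p\to L^q$ is bounded for every smooth $\phi$ with non-degenerate Hessian on $\overline\Omega$.
\item[(b)] There is a function $h\in C_0^\infty(\R^m)$, independent of $\alpha,p,q$ and arbitrarily small in $C^\infty$, such that for the phase \eqref{phase} the operator $\BR^{-\alpha}_\phi:L^p\to L^q$ is unbounded whenever $p>2$ or $q<2$.
\end{itemize}
\end{thm}

For positive order, the Bochner--Riesz conjecture predicts boundedness on $L^p$ when $\delta>\max\{0,(n+1)|1/p-1/2|-1/2\}$. It has recently been proved for the sphere in $\R^3$ \cite{OA2}. For hyperbolic hypersurfaces, no finite amount of smoothness suffices.

\begin{thm}\label{thmpos}
\begin{itemize}
\item[(a)] For every integer $k\ge2$ there is a function $h\in C^k(\R^m)$ such that, for the phase \eqref{phase}, $\BR^\delta_\phi$ is unbounded on $L^p(\R^{n+1})$ whenever
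\begin{equation}\label{bad}
0<\delta<\frac mk\,\Big|\frac1p-\frac12\Big| .
\end{equation}
\item[(b)] Let $X$ be the set of all $\phi\in C^2(\overline\Omega)$ with $\phi(0)=0$ whose Hessian is everywhere non-degenerate with exactly $m$ negative eigenvalues. The conclusion of {\rm(a)}, with $k=2$, holds for a residual set of $\phi\in X$.
\end{itemize}
\end{thm}

Hence the predicted range is wrong for every $2<p<2+2/(n-m/k)$. For surfaces in $\R^3$ this reads $2<p<3+1/(2k-1)$. In particular, the prediction fails for all $2<p<10/3$ on a typical $C^2$ surface of negative curvature.

We do not decide whether \eqref{stein} holds on the critical line for all smooth hypersurfaces {\it over $\R$}, and the examples given here do not disprove it. Theorems \ref{thmK} and \ref{thmneg} show, however, that a proof would have to use characteristic zero, and could not go through the corresponding Bochner--Riesz estimate. Except for Theorem \ref{thmneg} and the case of characteristic two noted above, we do not claim that our exponents are sharp.

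The proofs rest on the anisotropic scaling which is used to prove positive results in \cite{Le}, \cite{Va}, \cite{BMV2}. We use it in the opposite direction, to make a very rough perturbation as small as we please. The singular pencils of quadratic forms in Section \ref{pencil} are modelled on Bourgain's counterexample to H\"ormander's conjecture \cite{Bo}; see also Wisewell \cite{Wi}. The new point is that the Frobenius map places such a pencil inside a translation-invariant problem. For multipliers we use the classical fact that a rapidly oscillating symbol has large $L^p\to L^q$ norm unless $p\le2\le q$ (see H\"ormander \cite{Ho}). Small oscillating perturbations were used by Sj\"olin \cite{Sj} in the affine restriction problem, and Cairo and Zhang \cite{CZ} have exploited finite smoothness in the Mizohata--Takeuchi problem.

\bigskip

\noindent\textsc{Convention:} The letters $c,C$ denote positive constants which may change from line to line but never depend on the scales $R$, $L$ or the index $j$. We write $A\lesssim A'$ for $A\le CA'$. On $\R^{n+1}$ the Fourier transform is defined with the kernel $e^{-2\pi ix\cdot\xi}$.

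\section{Reduction to perturbations at unit scale}\label{red}

\subsection{The extension operator}
Let $Q$ have coefficients in $\cO$.

\begin{lem}\label{scaleK}
Let $v_0\in\cO^\kappa$ and $\sigma,e\in\cO\setminus\{0\}$ with $|e|^2\le|\sigma|$. Suppose that
$$h(v_0+\sigma v)=e^2H(v)\qquad\text{for all }v\in\cO^\kappa,$$
and that $|f|=1$ on $\cO^n$. Then for $2\le r<\infty$,
\begin{align}
\|\ext_{B+h}\|_{L^q\to L^r}&\ge|e|^{n/q'-(n+2)/r}\,\|\ext_{B+H}f\|_r,\label{sc1}\\
\|\ext_{B+h}\|^r_{L^\infty\to L^r}&\ge|\sigma|^\kappa\,|e|^{nr-2n-2}\,\|\ext_{B+H}f\|^r_r.\label{sc2}
\end{align}
\end{lem}

\begin{proof}
For $(u_0,w_0)\in\cO^{n-\kappa}$, define the affine map
$$
\Lambda(u,v,w):=(u_0+\sigma^{-1}e^2u,\ v_0+\sigma v,\ w_0+ew).
$$
It maps $\cO^n$ into itself with Jacobian $|e|^n$, and on $\cO^n$ we have
$$(B+h)\circ\Lambda=e^2(B+H)+\text{an affine function}.$$
Put $f_\Lambda:=f\circ\Lambda^{-1}$ on $\Lambda(\cO^n)$ and $f_\Lambda:=0$ elsewhere. A linear change of the variables $(x,t)$, with Jacobian $|e|^{n+2}$, gives
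$$
\|\ext_{B+h}f_\Lambda\|_r=|e|^{n-(n+2)/r}\|\ext_{B+H}f\|_r,\qquad\|f_\Lambda\|_q=|e|^{n/q}.
$$
This proves \eqref{sc1}.

As $(u_0,w_0)$ varies, the sets $\Lambda(\cO^n)$ partition $\cO^\kappa\times(v_0+\sigma\cO^\kappa)\times\cO^{n-2\kappa}$ into $|\sigma|^\kappa|e|^{-n}$ pieces. Choose one map $\Lambda$ for each piece. For independent random signs we have $|\sum\pm f_\Lambda|\le1$, and since $r\ge2$,
$$
\mathbb E\Big|\sum_\Lambda\pm\ext_{B+h}f_\Lambda\Big|^r\ge\Big(\sum_\Lambda|\ext_{B+h}f_\Lambda|^2\Big)^{r/2}\ge\sum_\Lambda|\ext_{B+h}f_\Lambda|^r .
$$
Integrating in $(x,t)$ gives \eqref{sc2}.
\end{proof}

On the critical line the power of $|e|$ in \eqref{sc1} vanishes. Thus the perturbation can be made arbitrarily small at no cost.

\subsection{The multiplier}
For $M\in L^1_{\rm loc}(\R^{n+1})$, let $\|M\|_{p,q}$ be the best constant in
$$
\Big|\int M\,\widehat F\,\widehat G\Big|\le\|M\|_{p,q}\|F\|_p\|G\|_{q'},\qquad \widehat F,\widehat G\in C_0^\infty(\R^{n+1}).
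$$
This is finite if the multiplier operator is bounded from $L^p$ to $L^q$. The converse holds for integrable $M$ if $p<\infty$ and $q>1$. Exchanging $F$ and $G$, and changing variables by an invertible affine map $\Lambda$, we find that
\begin{equation}\label{inv}
\|M\|_{p,q}=\|M\|_{q',p'},\qquad\|M\|_{p,q}=|\det\Lambda|^{1/p-1/q}\,\|M\circ\Lambda\|_{p,q}.
\end{equation}
Introduce the box
$$
\Box:=\{(u,v,w,\tau):\ |u|,\,|w|,\,|\tau+\tfrac12|\le\tfrac1{10},\ \ |v|\le1\}.
$$

\begin{lem}\label{scaleR}
Let $\varepsilon,\sigma>0$, and suppose that $h(v_0+\sigma v)=\varepsilon H(v)$ for $|v|\le1$. Put
$$
\Lambda(u,v,w,\tau):=\Big(\frac\varepsilon\sigma u,\ v_0+\sigma v,\ \sqrt\varepsilon\,w,\ \varepsilon\tau+\frac\varepsilon\sigma\,u\cdot v_0\Big),
$$
and assume that $\chi=1$ on $\Lambda(\Box)$. Then there is a function $M$ which agrees with $(\tau-B-H)_+^\delta$ on $\Box$ and satisfies
$$
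\|M^\delta_{B+h}\|_{p,q}=\varepsilon^{\delta+\frac{n+2}2(\frac1p-\frac1q)}\,\|M\|_{p,q}.
$$
\end{lem}

\begin{proof}
We have $\det\Lambda=\varepsilon^{(n+2)/2}$, and $(\tau-B-h)\circ\Lambda=\varepsilon(\tau-B-H)$ on $\Box$. Take $M:=\varepsilon^{-\delta}M^\delta_{B+h}\circ\Lambda$ and apply \eqref{inv}.
\end{proof}

\section{The Frobenius map and singular pencils of quadratic forms}\label{pencil}

\subsection{Pencils which are singular at all times: an informal discussion}
Let $A$ be a quadratic form, let $R=|\lambda|$ be large, and test $\ext_B$ on $f=\psi(\lambda A)$. At the time $t=\lambda s$, $|s|\le1$, the function $\ext_Bf(\cdot,t)$ is a Gauss integral for the form $\lambda(A+sB)$. If $A+sB$ is non-degenerate, its $L^2$ mass is spread over a set of measure about $R^n$. This happens for most $s$, since the determinant of $A+sB$ is a polynomial in $s$ with leading coefficient $\det B\ne0$.

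A pencil with a term of higher degree in $s$ can be singular for every $s$. The mass is then confined to a smaller set at all times, as in Bourgain's example \cite{Bo}. Over $\R$ no such term can occur for an extension operator, because its phase is linear in $t$. In characteristic $\ell$, however, the map $t\mapsto t^\ell$ is additive. So $t\mapsto\psi(t^\ell a)$ is a character, and equals $\psi(ta')$ for some $a'$. A term $s^\ell D(v)$ can therefore be produced by a perturbation $H(v)$. This perturbation is rough, but by Lemma \ref{scaleK} roughness costs nothing on the critical line.

\subsection{Precise construction of the pencils}
We use the Cartier operator
$$
\Ca\Big(\sum_ic_i\varpi^i\Big):=\sum_i(c_{\ell i+\ell-1})^{1/\ell}\,\varpi^i .
$$

\begin{lem}\label{cartier}
We have $\Ca(\cO)\subset\cO$, and $\psi(t\,\Ca(a))=\psi(t^\ell a)$ for all $t,a\in K$.
\end{lem}

\begin{proof}
If $i<0$, then $\ell i+\ell-1<0$, which gives the inclusion. The identity $\Ca(t^\ell a)=t\,\Ca(a)$ follows from the definition when $t$ is a monomial. It extends to all $t$, because $\Ca$ and $t\mapsto t^\ell$ are additive and continuous. Finally, the coefficient of $\varpi^{-1}$ in $\Ca(a)$ is $c_{-1}^{1/\ell}$, which has the same trace as $c_{-1}$. Hence $\psi\circ\Ca=\psi$.
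\end{proof}

\begin{lem}\label{singular}
There are quadratic forms $Q$ on $K^{n-2\kappa}$, $A$ on $K^n$ and $D$ on $K^\kappa$, with coefficients in $\cO$, which have the following properties. The Hessian of $Q$ is invertible over $\cO$. For every $s\in\cO$ there are matrices $U_s,W_s$ with entries in $\cO$ such that the form
$$P_s(u,v,w):=A(u,v,w)+sB(u,v,w)+s^\ell D(v)$$
satisfies
$$
P_s(u+U_sa,\ v+a,\ w+W_sa)=P_s(u,v,w)\qquad\text{for all }a\in K^\kappa .
$$
\end{lem}

\begin{proof}
{\it The case of odd $\ell$.} Assume first that $n=\ell$, so that $\kappa=1$. In coordinates $z_0,\dots,z_{\ell-1}$, summing over ordered pairs, put
$$
B:=\sum_{i+j=\ell-1}z_iz_j,\qquad A:=\sum_{i+j=\ell-2}z_iz_j,\qquad D:=-z_{\ell-1}^2 .
$$
With $u:=2z_0$, $v:=z_{\ell-1}$ and $w:=(z_1,\dots,z_{\ell-2})$, the form $B$ is as in \eqref{phase}, and the Hessian of $Q$ is twice a permutation matrix. Apply the symmetric matrix of $P_s$ to the vector $b$ with entries $b_j:=(-s)^{\ell-1-j}$. For $0\le i\le\ell-2$, the $i$-th entry of the result is
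$$b_{\ell-2-i}+s\,b_{\ell-1-i}=(-s)^{i+1}+s(-s)^i=0 .$$
The last entry is $s\,b_0-s^\ell b_{\ell-1}=0$, since $\ell$ is odd. Thus $P_s$ is invariant under translation by multiples of $b$. The vector $b$ has entries in $\cO$ and $v$-coordinate $1$, as required.

For general $n$, take the direct sum of $\kappa$ such blocks, and add to $Q$ the squares of the remaining $n-\ell\kappa$ variables.

{\it The case $\ell=2$.} If $n=4$, put $B:=u_1v_1+u_2v_2$, $A:=u_1u_2$ and $D:=v_1v_2$. Then
$$P_s=(u_1+sv_2)(u_2+sv_1),$$
and we may take $U_s(a_1,a_2):=(-sa_2,-sa_1)$. For general even $n$, take the direct sum of $\kappa/2$ such blocks. If two variables remain, put $Q:=w_1w_2$.
\end{proof}

\section{The lower bounds at unit scale}\label{lower}

\subsection{A prototypical perturbation for the extension operator}
From now on, over $K$, the form $Q$ is that of Lemma \ref{singular}.

\begin{prop}\label{protoK}
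Let $\lambda\in K$ with $R:=|\lambda|\ge1$. There are a function $H:\cO^\kappa\to\cO$, constant on the cosets of $\lambda^{-1}\cO^\kappa$, and a function $f$ with $|f|=1$ on $\cO^n$, such that
$$
\|\ext_{B+H}f\|_r^r\ge R^{1-(n-\kappa)(r/2-1)},\qquad 2\le r<\infty .
$$
\end{prop}

\begin{proof}
Choose a representative in each coset of $\lambda^{-1}\cO^\kappa$ in $\cO^\kappa$, and let $\tilde v$ denote the representative of the coset of $v$. Put
$$
H(v):=\Ca\big(\lambda^{1-\ell}D(\tilde v)\big),\qquad f:=\psi(\lambda A)\,1_{\cO^n}.
$$
By Lemma \ref{cartier}, $H$ takes its values in $\cO$. Let $t=\lambda s$ with $s\in\cO$. The same lemma gives
$$
\psi(tH(v))=\psi\big(\lambda s^\ell D(\tilde v)\big)=\psi\big(\lambda s^\ell D(v)\big),
$$
where the last step holds because $D(v)-D(\tilde v)\in\lambda^{-1}\cO$ and $\psi$ is trivial on $\cO$. Therefore $\ext_{B+H}f(\cdot,t)$ is the Fourier transform of
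$$g_s:=\psi(\lambda P_s)\,1_{\cO^n}.$$

The function $g_s$ is invariant under translation by $\lambda^{-1}\cO^n$. By Lemma \ref{singular} it is also invariant under translation by $(U_sa,a,W_sa)$ for $a\in\cO^\kappa$. Hence it is invariant under the compact open subgroup
$$
\Gamma_s:=\big\{(u,v,w)\in\cO^n:\ (u-U_sv,\ w-W_sv)\in\lambda^{-1}\cO^{n-\kappa}\big\},
$$
whose measure is $R^{-(n-\kappa)}$ by Fubini's theorem. It follows that $\widehat{g_s}$ is supported in the annihilator of $\Gamma_s$, which has measure $R^{n-\kappa}$. Since $\|\widehat{g_s}\|_2=1$, H\"older's inequality yields
$$\|\widehat{g_s}\|_r^r\ge R^{-(n-\kappa)(r/2-1)}.$$
It remains to integrate over $t\in\lambda\cO$, a set of measure $R$.
\end{proof}

\begin{rem}
The construction also works over a finite field $\F$ of characteristic $\ell$. The graph of $B+D^{1/\ell}$ is the algebraic hypersurface $(\tau-B)^\ell=D$, of degree $2\ell$. Summing first in $u$ shows that the Fourier transform of its normalized counting measure is bounded by $(\#\F)^{-n/2}$ away from the origin, which is the optimal decay. Nevertheless, the argument above shows that its $L^\infty\to L^r$ extension constant, in the normalization of \cite{MT}, tends to infinity with $\#\F$ for $2\le r<2+2/(n-\kappa)$.
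\end{rem}

\subsection{A prototypical perturbation for the multiplier}
Fix a real function $a\in C_0^\infty(\R^m)$, supported in $|v|<2$ and equal to $1$ for $|v|\le1$. For $L\ge1$ put
\begin{equation}\label{HL}
H_L(v):=a(v)\cos(L|v|^2),\qquad\text{so that}\qquad\|\partial^\beta H_L\|_\infty\le C_\beta L^{|\beta|}.
\end{equation}

\begin{prop}\label{protoR}
Let $\delta>-1$, $2\le p\le\infty$ and $1\le q\le\infty$. If $L$ is sufficiently large and $M=(\tau-B-H_L)_+^\delta$ on $\Box$, then
$$\|M\|_{p,q}\ge c\,L^{m(1/2-1/p)}.$$
\end{prop}

\begin{proof}
Fix non-negative functions $\beta_1(u,w,\tau)$ and $\beta_2(v)$ in $C_0^\infty$ such that $\beta_1\beta_2$ is supported in $\Box$, $\beta_1\not\equiv0$, and $\beta_2=1$ for $|v|\le1/2$. Define
$$\widehat{F_L}:=-\beta_1(u,w,\tau)\,\beta_2(v)\cos(L|v|^2),$$
and fix $G$ with $\widehat G\in C_0^\infty$ equal to $1$ on $\Box$.

The Fourier transform of $e^{\pm iL|v|^2}$ has constant modulus $CL^{-m/2}$, and $\widehat{\beta_2}$ is integrable. Hence $\|F_L\|_\infty\lesssim L^{-m/2}$. Since $\|F_L\|_2\lesssim1$, we get
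\begin{equation}\label{FL}
\|F_L\|_p\lesssim L^{-m(1/2-1/p)}.
\end{equation}

On $\Box$ we have $-0.71\le\tau-B\le-0.3$. So $M$ vanishes there unless $\cos(L|v|^2)$ is negative, and consequently $M\widehat{F_L}\ge0$ everywhere. For large $L$, the set of $v$ with $|v|\le1/2$ and $\cos(L|v|^2)\le-0.9$ has measure at least $c$, as one sees in polar coordinates. For these $v$ we have $0.19\le\tau-B-H_L\le0.7$ on $\Box$. Therefore
$$\int M\,\widehat{F_L}\,\widehat G=\int M\,\widehat{F_L}\ge c .$$
Together with \eqref{FL}, this proves the proposition.
\end{proof}

The proof used only that the symbol vanishes below the graph and is bounded from below by $c(\tau-\phi)^\delta$ above it. Our counterexamples therefore do not depend on the choice of a defining function for the hypersurface.

\section{Superposition of scales: proofs of Theorems \ref{thmK}, \ref{thmneg} and \ref{thmpos}}\label{glue}

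\subsection{Proof of Theorem \ref{thmK}}
We recall the notion of smoothness over $K$ (see \cite{Sc} for one variable). For a function $g:\cO\to K$, let $\Phi_jg(x_0,\dots,x_j)$ be its $j$-th divided difference, a symmetric function of $j+1$ distinct points. For $h:\cO^\kappa\to K$ and a multi-index $\beta$, let $\Phi_\beta h$ be obtained by applying $\Phi_{\beta_i}$ in the $i$-th variable for each $i$. We say that $h\in C^k$ if $\Phi_\beta h$ extends continuously to all tuples for $|\beta|\le k$. This is a Banach space with norm $\max_{|\beta|\le k}\|\Phi_\beta h\|_\infty$. The values of $\Phi_\beta h$ on the diagonal are the Hasse derivatives of $h$. We put $C^\infty:=\bigcap_kC^k$.

\begin{lem}\label{smooth}
If $h$ is constant on the closed balls of radius $\rho\le1$, then $h\in C^\infty$, all its derivatives of positive order vanish, and $\|h\|_{C^k}\le\rho^{-k}\|h\|_\infty$.
\end{lem}

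\begin{proof}
Let $g$ be the indicator function of a closed ball of radius $\rho$ in $\cO$, and let $j\ge1$. On the open set where $x_0,\dots,x_j$ lie in one ball of radius $\rho$, we have $\Phi_jg=0$. Every other tuple has a neighbourhood on which $|x_i-x_{i'}|>\rho$ for some fixed $i,i'$. There $\Phi_jg$ is a difference of two values of $\Phi_{j-1}g$, divided by $x_i-x_{i'}$. By induction, $\Phi_jg$ extends continuously and is bounded by $\rho^{-j}$.

Now $h$ is a finite linear combination of tensor products of such functions $g$, with coefficients bounded by $\|h\|_\infty$. The lemma follows from the ultrametric inequality.
\end{proof}

For $j\ge1$ put $v_j:=(\varpi^j,0,\dots,0)$ and $\sigma_j:=\varpi^{j+1}$. The balls $v_j+\sigma_j\cO^\kappa$ are pairwise disjoint. Given $\lambda_j$ and $e_j$, let $H_j$ and $f_j$ be the functions of Proposition \ref{protoK} for $\lambda=\lambda_j$, and write
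$$R_j:=|\lambda_j|,\qquad\rho_j:=|\sigma_j|/R_j .$$
Define $h_j(v_j+\sigma_jv):=e_j^2H_j(v)$ for $v\in\cO^\kappa$, and $h_j:=0$ elsewhere. Put $h:=\sum_jh_j$. By Lemma \ref{smooth},
\begin{equation}\label{Ck}
\|h_j\|_{C^k}\le|e_j|^2\rho_j^{-k}.
\end{equation}
If the right-hand side tends to $0$, the series converges in $C^k$, and all derivatives of $h$ of orders $1,\dots,k$ vanish. Then $\phi=B+h$ has the same Hessian as $B$. Both of the following choices satisfy $|e_j|^2\le|\sigma_j|$.

\medskip
\noindent{\bf Part (a).} Take $\lambda_j:=\varpi^{-j}$ and $|e_j|:=\rho_j^{\,j}$. By \eqref{Ck}, $h\in C^\infty$. On the critical line, \eqref{sc1} and Proposition \ref{protoK} give
$$
\|\ext_\phi\|^r_{L^q\to L^r}\ge R_j^{1-(n-\kappa)(r/2-1)}\qquad\text{for every }j .
$$
The exponent is positive when $r<2+2/(n-\kappa)$.

\medskip
\noindent{\bf Part (b).} Take $\lambda_j:=\varpi^{-j^2}$, and let $|e_j|$ be as large as possible subject to $|e_j|^2\le|\varpi|^j\rho_j^k$. By \eqref{Ck}, $h\in C^k$. Moreover $|\sigma_j|=R_j^{o(1)}$ and $|e_j|^2=R_j^{-k+o(1)}$ as $j\to\infty$. With $\gamma:=r/2-1$ we have $nr-2n-2=2(n\gamma-1)$. Hence \eqref{sc2} and Proposition \ref{protoK} give
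$$
\|\ext_\phi\|^r_{L^\infty\to L^r}\ge R_j^{-k(n\gamma-1)+1-(n-\kappa)\gamma+o(1)}=R_j^{(k+1)-((k+1)n-\kappa)\gamma+o(1)}.
$$
This tends to infinity when $\gamma<1/(n-\kappa/(k+1))$, as claimed.

\medskip
\noindent{\bf Fourier decay and the Stein--Tomas estimate.} These hold for any measurable $h$. Since $|\ext_\phi1|\le1$, we may assume that $|t|>1$. In the integral defining $\ext_\phi1(x,t)$, the integration in $u$ confines $v$ to a ball of measure $|t|^{-\kappa}$. Squaring the integral in $w$ and substituting $w'=w+b$ bounds its square by the measure of the set of $b$ with $tQ''b\in\cO^{n-2\kappa}$. This measure is $|t|^{-(n-2\kappa)}$, since the Hessian $Q''$ is invertible over $\cO$. Thus $|\ext_\phi1(x,t)|\le|t|^{-n/2}$.

Let $r=2+4/n$. Interpolating the last bound with Plancherel's theorem, we see that convolution with $\ext_\phi1(\cdot,t)$ maps $L^{r'}(K^n)$ to $L^r(K^n)$ with norm at most $|t|^{-2/r}$. Since $|t|^{-2/r}\in L^{r/2,\infty}(K)$, the weak-type Young inequality in $t$ shows that $\ext_\phi\ext_\phi^*:L^{r'}\to L^r$ is bounded. Hence $\ext_\phi:L^2\to L^r$ is bounded. \qed

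\subsection{Proof of Theorem \ref{thmneg}}
\noindent{\bf Part (a).} This is a standard consequence of the Stein--Tomas theorem, which we include for completeness. Let $1/p_0:=1/2+1/(n+2)$, and let $\Sigma_j$, $j\in\mathbb Z$, be the part of $\supp\chi$ on which $2^{-j-1}<|\tau-\phi(\xi)|\le2^{-j}$. Plancherel's theorem, and the Stein--Tomas theorem applied to the vertical translates of the graph, give
$$
\sup_j\|\widehat F\|_{L^2(\Sigma_j)}\le\|F\|_2,\qquad\sup_j2^{j/2}\|\widehat F\|_{L^2(\Sigma_j)}\lesssim\|F\|_{p_0}.
$$
We apply real interpolation with parameters $(\theta,2)$, $0<\theta<1$, using the identity $(\ell^\infty_0,\ell^\infty_{1/2})_{\theta,2}=\ell^2_{\theta/2}$ for weighted vector-valued sequence spaces \cite[Theorem 5.6.1]{BL}. Since $L^p\subset L^{p,2}$ for $p\le2$, we obtain
\begin{equation}\label{weight}
\big\|\,|\tau-\phi|^{-\alpha(p)}\widehat F\,\big\|_{L^2(\supp\chi)}\lesssim\|F\|_p,\qquad\alpha(p):=\frac{n+2}2\Big(\frac1p-\frac12\Big),
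\end{equation}
whenever $0<\alpha(p)<1/2$. For $\alpha(p)=0$ this is Plancherel's theorem.

If $p\le2\le q$ satisfy \eqref{line}, then $\alpha(p)$ and $\alpha(q')$ are non-negative with sum $\alpha<1/2$. The Cauchy--Schwarz inequality and \eqref{weight} then show that $\|M_\phi^{-\alpha}\|_{p,q}<\infty$.

\medskip
\noindent{\bf Part (b).} Put $v_j:=(2^{-j},0,\dots,0)$ and $\sigma_j:=2^{-j-3}$, and define
\begin{equation}\label{hreal}
h(v):=\sum_{j\ge j_0}\varepsilon_j\,H_{L_j}\Big(\frac{v-v_j}{\sigma_j}\Big).
\end{equation}
The terms have disjoint supports. By \eqref{HL}, the $C^k$ norm of the $j$-th term is at most $C_k\,\varepsilon_j(L_j/\sigma_j)^k$. Suppose that $L_j\to\infty$ and $\varepsilon_j/\sigma_j\to0$. Then the images of $\Box$ under the maps of Lemma \ref{scaleR} shrink to the origin. That lemma and Proposition \ref{protoR} give, for $p\ge2$ and all large $j$,
\begin{equation}\label{master}
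\|M^\delta_{B+h}\|_{p,q}\ge c\,\varepsilon_j^{\delta+\frac{n+2}2(\frac1p-\frac1q)}\,L_j^{m(1/2-1/p)}.
\end{equation}

Choose $L_j:=2^j$ and $\varepsilon_j:=2^{-j^2}$. Then \eqref{hreal} converges in $C^\infty$, and $h\to0$ in $C^\infty$ as $j_0\to\infty$. For $\delta=-\alpha$ and $(p,q)$ as in \eqref{line}, the exponent of $\varepsilon_j$ in \eqref{master} is zero. Hence the norm is infinite if $p>2$. The case $q<2$ follows from the first identity in \eqref{inv}, since $(q',p')$ also satisfies \eqref{line}. \qed

\subsection{Proof of Theorem \ref{thmpos}}
By \eqref{inv} we may assume that $p>2$.

\medskip
\noindent{\bf Part (a).} In \eqref{hreal}, choose $L_j:=2^{j^2}$ and $\varepsilon_j:=2^{-j}(\sigma_j/L_j)^k$. The series converges in $C^k$, and $\|h\|_{C^k}\lesssim2^{-j_0}$. Since $\varepsilon_j=L_j^{-k+o(1)}$, estimate \eqref{master} with $q=p$ gives
$$\|M^\delta_{B+h}\|_{p,p}\ge L_j^{m(1/2-1/p)-k\delta+o(1)}.$$
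This tends to infinity under the condition \eqref{bad}.

\medskip
\noindent{\bf Part (b).} The set $X$ is open in the Banach space $\{\phi\in C^2(\overline\Omega):\phi(0)=0\}$. For $N\ge1$, let $X_N$ consist of those $\phi\in X$ for which $\|M^\delta_\phi\|_{p,p}\le N$ for some pair $(\delta,p)$ with
$$2\le p\le\infty,\qquad\frac1N\le\delta\le\frac m2\Big(\frac12-\frac1p\Big)-\frac1N .$$
The admissible pairs $(\delta,1/p)$ form a compact set. For fixed $F$ and $G$, the quantities $\int M^\delta_\phi\widehat F\widehat G$, $\|F\|_p$ and $\|G\|_{p'}$ depend continuously on $(\phi,\delta,1/p)$. Therefore $X_N$ is closed in $X$, and it suffices to show that it has empty interior.

Let $\phi\in X$, let $P$ be its Taylor polynomial of degree two at $0$, and let $\zeta\in C_0^\infty(\R^n)$ equal $1$ near $0$. Then
$$\phi-\zeta(\cdot/\rho)\,(\phi-P)\longrightarrow\phi\quad\text{in }C^2\quad\text{as }\rho\to0 .$$
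We may thus assume that $\phi=P$ near $0$. After a linear change of $\xi$, and the subtraction of a linear function of $\xi$ from $\tau$, we then have $\phi=B$ near $0$. By \eqref{inv}, these changes preserve the norms $\|\cdot\|_{p,p}$.

In the new coordinates, add to $\phi$ the function $h(v)$ from part (a), with $k=2$ and $j_0$ large. This perturbation is arbitrarily small in $C^2$. The proof of \eqref{master} involves the multiplier only in arbitrarily small neighbourhoods of the origin, so it applies to $\phi+h$. Hence $\phi+h\notin X_N$, and the proof is complete. \qed

\end{document}
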